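\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{teo}{Theorem}
\newtheorem{lema}{Lemma}[section]
\newtheorem{cor}[lema]{Corollary}
\newtheorem{propo}[lema]{Proposition}
\newtheorem{defi}[lema]{Definition}
\newtheorem{prob}{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\wt}{\widetilde}

\title{A closing lemma for area-contracting maps\\ of compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $C^r$ maps, $r>1$, which contract two-dimensional areas on a compact manifold $M$ of any dimension. They need not be invertible. We prove that every ergodic measure is a limit of periodic measures, with at most $b_1(M)$ exceptions, and that the exceptions are irrational rotations. The proof goes through a one-dimensional model of the dynamics. The bound $b_1(M)$ is attained, and the result is false for $r=1$.
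\end{abstract}

\section{Area contraction}

This paper deals with two questions about a dissipative map: whether its invariant measures are approximated by its own periodic orbits, and whether it has a one-dimensional model which retains these measures.

For hyperbolic measures of diffeomorphisms, the first question was settled by Katok~\cite{K}. When a Lyapunov exponent vanishes, a global argument is needed. Crovisier and Pujals~\cite{CP} found one for the \emph{strongly dissipative} diffeomorphisms of the disc, now also called mildly dissipative. These are the area-contracting $C^r$ embeddings, $r>1$, whose typical stable manifolds are assumed to separate the disc. For such a map, the support of each invariant measure lies in the closure of the periodic points. This closing lemma was localized to invariant cellular continua in~\cite{CPT}. Dujardin~\cite{D} proved an analogue for dissipative polynomial automorphisms of $\CC^2$, where rotations appear as exceptions.

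The second question is answered in~\cite{CP}, under the same hypotheses, by a semi-conjugacy to a map of a real tree. Boro\'nski and \v Stimac~\cite{BS} refined this model for certain H\'enon and Lozi attractors.

Here we keep only the contraction of areas and the regularity. No separation is assumed, the dimension and the topology of the manifold are arbitrary, and critical points are allowed. Moreover, we approximate the measure itself rather than its support. On a general manifold some measures cannot be approximated; we identify them and bound their number. The result is a discrete-time relative of the Bendixson criteria of Smith~\cite{Sm} and Li--Muldowney~\cite{LM} for area-contracting flows.

\bigskip

Let $M$ be a compact connected Riemannian manifold of dimension $d\geq2$, possibly with boundary, and let $b_1(M)$ be its first Betti number.

\begin{defi}
A $C^1$ map $f\colon M\to M\setminus\partial M$ is \emph{area-contracting} if $\sup_x\|\wedge^2Df^n(x)\|<1$ for some $n\geq1$.
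\end{defi}

An ergodic probability measure is \emph{periodic} if it is carried by a periodic orbit, and \emph{aperiodic} otherwise. A continuum $C$ is \emph{contracted} if $\diam f^n(C)\to0$. The \emph{leaf} $K(x)$ is the closure of the union of the contracted continua containing $x$. Note that $f(K(x))\subset K(f(x))$.

Our first result replaces the separation hypothesis.

\begin{teo}\label{t.leaf}
Let $f$ be an area-contracting $C^r$ map, $r>1$, and let $\mu$ be aperiodic. For $\mu$-almost every $x$ the leaf $K(x)$ is contracted. More precisely, for $n$ large, $f^n(K(x))$ lies in the local stable manifold of $f^n(x)$, which has codimension one.
\end{teo}

For an embedding of a surface, this implies that both stable branches of $x$ reach $\partial M$, as required in~\cite{CP}. The example of~\cite[Section 4.3]{CP} shows that periodic measures must be excluded.

Collapsing the leaves gives the one-dimensional model. A \emph{local dendrite} is a locally connected metric continuum containing finitely many circles. If it contains none, it is a compact real tree.

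\begin{teo}\label{t.reduction}
Let $f$ be an area-contracting $C^r$ map, $r>1$. There is a semi-conjugacy $\pi\colon(M,f)\to(X,h)$ onto a continuous map of a local dendrite, in which every finite graph has first Betti number at most $b_1(M)$. For every aperiodic $\mu$:
\begin{itemize}
\item[--] for $\mu$-almost every $x$, the point $\pi(x)$ is interior to an arc and its fiber is $K(x)$;
\item[--] $\pi_*\mu$ is non-atomic, and $\mu$ is the only invariant measure projecting to it;
\item[--] $\pi$ induces an isomorphism between the natural extensions of $\mu$ and $\pi_*\mu$.
\end{itemize}
\end{teo}

We call a measure an \emph{irrational rotation} if the system it defines is measurably isomorphic to an ergodic translation of $\RR/\ZZ\times\ZZ/q\ZZ$, for some $q\geq1$. The main result is the following.

\begin{teo}\label{t.closing}
Let $f$ be an area-contracting $C^r$ map, $r>1$. With at most $b_1(M)$ exceptions, every ergodic measure of $f$ is a weak-$*$ limit of periodic measures of $f$. Each exception is an irrational rotation.
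\end{teo}

The ergodic decomposition gives at once:

\begin{cor}
For such a map, if $b_1(M)=0$, the periodic points accumulate on or contain each point in the support of an invariant measure. For any $M$, if there are finitely many periodic points, there are finitely many ergodic measures.
\end{cor}

The bound in Theorem~\ref{t.closing} is attained. On a disc with $k\geq1$ holes, take a Morse--Smale flow pointing inwards, with an attracting cycle around each hole and $k-1$ dissipative saddles. For a generic $t>0$, its time-$t$ map has $k$ exceptional measures. Contraction of volume would not be enough: take a disc map with one source and an attracting irrational circle, and multiply it by a strong contraction of an interval.

The regularity cannot be lowered either.

\begin{teo}\label{t.C1}
There is an area-contracting $C^1$ map of the two-dimensional disc with an invariant Cantor set, conjugate to the dyadic odometer, which has a neighborhood containing no periodic point.
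\end{teo}

This map is not injective, and we leave the following question open.

\begin{prob}
Does Theorem~\ref{t.closing} hold for $C^1$ embeddings?
\end{prob}

\section{Stable manifolds}\label{s.stable}

A local stable manifold need not cut $f^n(M)$, since its boundary may meet this set. However $f^n(M)$ is so thin that most nearby discs have their boundary outside it. We pull such discs back, and observe that the hypersurfaces obtained at successive times are nested.

Until Section~\ref{s.C1}, $f$ is area-contracting and $C^r$, $r>1$. We fix a lift $\wt f$ to the universal cover $\wt M$, where contracted continua and leaves are defined as in $M$. A continuum of $\wt M$ is contracted if and only if its projection is.

We begin with the covering estimate of Douady and Oesterl\'e~\cite{DO}.

\begin{lema}\label{l.cover}
There are $\beta\in(0,1)$ and $C>0$ such that, for each $n$, we have $\|\wedge^2Df^n\|\leq Ce^{-\beta n}$, and $f^n(M)$ is covered by balls whose radii satisfy $\sum\rho_i^2\leq Ce^{-\beta n}$.
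\end{lema}
\begin{proof}
Given $\kappa>0$, choose $k$ with $\|\wedge^2Df^k\|<\kappa$. Let $\sigma_1\geq\sigma_2$ be the two largest singular values of $Df^k(z)$. Replace each by its maximum with a positive constant, so small that $\sigma_1\sigma_2\leq\kappa$ still holds. For $\rho$ uniformly small, $f^k(B(z,\rho))$ lies within $2\sigma_2\rho$ of a segment of length $2\sigma_1\rho$. It is thus covered by at most $3\sigma_1/\sigma_2$ balls of radius $8\sigma_2\rho$. If $\kappa$ is small, the radii have decreased and the sum of their squares has been at least halved. It remains to iterate.
\end{proof}

Let $\mu$ be aperiodic. Almost every pair for $\mu\times\mu$ is recurrent and off the diagonal, so it is not asymptotic. Hence
\begin{equation}\label{e.null}
\mu\{y:\ d(f^n(y),f^n(z))\to0\}=0\quad\text{for every }z\in M.
\end{equation}
In particular the top Lyapunov exponent is non-negative; otherwise the stable set of a typical point would be a neighborhood of it~\cite{R}. The other exponents are then at most $-\beta$.

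We set $\delta=\beta/100$. Let $\hat\mu$ be the natural extension of $\mu$. For a point $\xi$ of this extension, $\xi_n$ denotes its iterates and $x\in M$ its projection. On $\RR\times\RR^{d-1}$ we use the norm $\max(|t|,|s|)$, where $|s|$ is Euclidean, and $\square(\eps)$ is the closed ball of radius $\eps$.

\begin{lema}[Pesin charts]
For almost every $\xi$ there are a chart $\varphi_\xi=\exp_x\circ L_\xi$, with $L_\xi$ linear, and $\eps(\xi)>0$, both measurable in $\xi$, such that $e^{-\delta}\leq\eps(\xi_1)/\eps(\xi)\leq e^\delta$ and $\|L_\xi^{\pm1}\|\leq1/\eps(\xi)$, and such that on $\square(\eps(\xi))$
$$\varphi_{\xi_1}^{-1}\circ f\circ\varphi_\xi(t,s)=(at,As)+g(t,s),$$
with $|a|\geq e^{-\delta}$, $\|A\|\leq e^{-\beta/2}$, $g(0)=0$ and $\|Dg\|\leq\delta^2$.
\end{lema}
\begin{proof}
We recall the construction of~\cite[Supplement]{KH} in a form which does not invert $Df$. The Oseledets theorem~\cite{R} gives a field of hyperplanes $E$ with $Df(E)\subset E$, carrying the exponents at most $-\beta$. The cocycle induced on $TM/E\simeq E^\perp$ has non-negative exponent. Define
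$$\|u\|_*^2=\sum_{k\geq0}e^{\beta k}\|Df^ku\|^2\ \text{ on }E,\qquad |u|_*=\inf_{k\geq0}e^{\delta k/2}|Df^ku|\ \text{ on }TM/E.$$
For these norms the diagonal blocks of $Df$ satisfy the required bounds. For each norm, its distortion $c$ relative to the Riemannian one satisfies $c\leq\mathrm{const}\cdot c\circ f$. So $c$ is tempered, and it is bounded by a function varying as slowly as we wish along the orbits of the natural extension. Multiplying $|\cdot|_*$ by a large function of this kind makes the off-diagonal block small; we include this block in $g$. Since $Df$ is H\"older, the nonlinear part is small on a ball of slowly varying radius.
\end{proof}

\paragraph{Boxes.} Fix $\xi$. Let $\eps_n=e^{-4\delta n}\eps(\xi)$ and $P_n=\varphi_{\xi_n}(\square(\eps_n))$, so that $\diam P_n\to0$. We write $(t_n,s_n)$ for the coordinates at time $n$, choosing the signs of $t_1,t_2,\dots$ so that $a>0$. For $z\in P_n$,
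\begin{equation}\label{e.box}
|s_{n+1}(f(z))|<e^{-\delta}\eps_{n+1},\qquad\text{and}\qquad \pm t_n(z)\geq e^{-\delta}\eps_n\ \Longrightarrow\ \pm t_{n+1}(f(z))>\eps_{n+1}.
\end{equation}
The cone $\{|s|\leq2|t|\}$ is forward invariant, and inside it $|t|$ is multiplied by at least $e^{-2\delta}$. Let $R_n=\bigcap_{j\leq n}f^{-j}(P_j)$. The usual cone argument gives the following.
\begin{itemize}
\item[--] Each \emph{horizontal} segment $\{s_0=\mathrm{const}\}$ of $P_0$ meets $R_n$ in a segment, which $t_n\circ f^n$ maps diffeomorphically onto $[-\eps_n,\eps_n]$.
\item[--] The local stable manifold $W(\xi)=\bigcap R_n$ is the graph of a $\frac12$-Lipschitz function of $s_0$. One has $f(W(\xi))\subset W(\xi_1)$, and $W(\xi)$ coincides with $f^{-1}(W(\xi_1))$ near $x$.
\end{itemize}

\paragraph{Walls.} The map $(t_n,|s_n|)$ is $O(e^{\delta n})$-Lipschitz on $P_n$. By Lemma~\ref{l.cover} it sends $f^n(M)\cap P_n$ to a compact set of area $O(e^{(2\delta-\beta)n})=o(\eps_n^2)$. Hence for $n\geq n_0$, where $n_0\geq1$ depends only on $\eps(\xi)$, there are two \emph{walls}
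$$\Delta_n^\pm=\{t_n\in T^\pm,\ |s_n|\leq r^\pm\}\subset P_n,$$
whose lateral boundaries $\{t_n\in T^\pm,\ |s_n|=r^\pm\}$ are disjoint from $f^n(M)$. Here $T^\pm\subset\pm(e^{-\delta}\eps_n,\eps_n)$ is a non-trivial compact interval and $r^\pm\in(e^{-\delta}\eps_n,\eps_n)$.

The function $t_n\circ f^n\colon f^{-n}(\Int\Delta_n^\pm)\to\Int T^\pm$ is proper. Approximate it in the $C^1$ topology by a smooth function. Take a value close to the middle of $T^\pm$, regular for this function and for its restriction to $\partial M$. The level set is a compact two-sided hypersurface of $M$, with boundary in $\partial M$. It crosses each horizontal segment of $R_n$ exactly once, transversally, along a graph. Let $Z_n^\pm$ be its component containing this graph.

Since $f^n(Z_n^\pm)\subset\Delta_n^\pm$, the hypersurface $Z_n^\pm$ meets $R_{n-1}$ only along this graph. By~\eqref{e.box}, the four sets $Z_n^\pm,Z_{n+1}^\pm$ are pairwise disjoint.

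Choose a lift $\wt x$ of $x$. We lift the subsets of $P_n$ near $\wt f^n(\wt x)$, and mark the lifts with a tilde. Let $\wt Z_n^\pm$ be the component of the preimage of $Z_n^\pm$ which meets $\wt R_n$; thus $\wt f^n(\wt Z_n^\pm)\subset\wt\Delta_n^\pm$. As $\wt M$ is simply connected, $\wt Z_n^\pm$ cuts it into two components. Let $U_n^\pm$ be the one not containing $\wt x$, and set $V_n=\wt M\setminus(U_n^-\cup U_n^+)$.

\begin{propo}\label{p.nested}
For $n\geq n_0$, the set $V_n$ is connected, its frontier is $\wt Z_n^-\cup\wt Z_n^+$, and $\overline{U_n^\pm}\subset U_{n+1}^\pm$. Every point of $\wt R_{n_0}$ on the side $\pm$ of $\wt W(\xi)$ belongs to $U_n^\pm$ for $n$ large.

Consequently, if a connected set $C\subset\wt M$ meets $\wt R_{n_0}$ on both sides of $\wt W(\xi)$, then $\wt f^n(C)$ meets $\wt P_n$ for all large $n$.
\end{propo}
\begin{proof}
The horizontal segment of $\wt R_n$ through $\wt x$ crosses the disjoint connected hypersurfaces $\wt Z_n^-,\wt Z_{n+1}^-,\wt Z_{n+1}^+,\wt Z_n^+$ once each, in this order, and $\wt x$ lies between the middle two. This gives the first assertion.

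Let $z\in\wt R_n\setminus\wt R_{n+1}$ be on the side $\pm$. The horizontal segment from $\wt W(\xi)$ to $z$ crosses $\wt Z_{n+1}^\pm$ once. Since $\wt W(\xi)$ is connected and avoids this hypersurface, $z\in U_{n+1}^\pm$. Finally, a connected set meeting $U_n^-$ and $U_n^+$ meets $\wt Z_n^+$.
\end{proof}

\paragraph{Blocks.} By Lusin's theorem, almost all of the natural extension is covered by countably many compact sets $B$ of positive measure, called \emph{blocks}, of the following kind. There is a closed cylinder $Q=I\times D$ in a chart such that, for $\xi\in B$, we have $x\in\Int Q$ and $Q\subset R_{n_0}(\xi)$. Moreover $W(\xi)\cap Q$ is the graph of a function $w_\xi\colon D\to\Int I$, continuous in $\xi$, with the side $+$ above it. Define the \emph{height}
$$v(t,s)=\hat\mu\{\xi\in B:\ w_\xi(s)<t\}.$$
By~\eqref{e.null}, each point and each graph meets only a null set of graphs. So $v$ is continuous and constant on each graph, and these constants are uniformly distributed in $[0,\hat\mu(B)]$.

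For almost every $\xi\in B$, each neighborhood of $\xi$ contains sets of positive measure of points with larger height and with smaller height. (Apply the corresponding fact about non-atomic measures on the line to each member of a countable basis.) For such a $\xi$, the graph of $w_\xi$ is an entire level set of $v$.

We call $\xi$ \emph{regular} if each of its iterates lies in a block, has this last property in every block containing it, and returns infinitely often to every such block. Almost every point is regular.

\begin{cor}\label{c.block}
Let $B$ be a block and $\wt Q$ a lift of its cylinder.
\begin{enumerate}
\item[(a)] For any $z\in\wt M$, the height is constant on $K(z)\cap\Int\wt Q$. Hence, if $\xi\in B$ is regular and $\wt x\in K(z)\cap\wt Q$, then $K(z)\cap\Int\wt Q\subset\wt W(\xi)$, and $z$ is asymptotic to $\wt x$.
\item[(b)] If $\xi$ is regular, then $K(\wt x)\subset\Int V_n$ for every $n\geq n_0$.
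\item[(c)] Take almost any $(\xi^1,\dots,\xi^m)\in B^m$, indexed by increasing height and lifted in $\wt Q$. For some arbitrarily large $n$, the boxes $P_n(\xi^i)$ are pairwise disjoint, and
$$V_n(\xi^j)\subset U_n^+(\xi^i),\qquad V_n(\xi^i)\subset U_n^-(\xi^j)\qquad\text{for }i<j.$$
\end{enumerate}
\end{cor}
\begin{proof}
(a) Suppose that a contracted continuum has two points of different heights in $\wt Q$. They are separated by the graphs of a set of $\xi$ of positive measure. By Proposition~\ref{p.nested}, all the corresponding points $x$ lie in one stable set, against~\eqref{e.null}. The union of two contracted continua through $z$ is contracted, so (a) follows by continuity of $v$.

(b) Consider a large time $n$ at which $\xi$ returns to a fixed block. Then $P_n$ lies in the interior of its cylinder, and the walls are disjoint from $W(\xi_n)$. By (a), $\wt f^n(K(\wt x))$ avoids $\wt\Delta_n^\pm$. So the connected set $K(\wt x)$ avoids $\wt Z_n^\pm$. The other values of $n$ follow by nesting.

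(c) The boxes are disjoint for infinitely many $n$, by recurrence of the tuple. Fix $l$ such that $\wt x^j\in U_l^+(\xi^i)$ and $\wt x^i\in U_l^-(\xi^j)$. For $n$ large, $\wt Z_n^+(\xi^i)$ passes close to $\wt x^i$, so it meets $U_n^-(\xi^j)$. If the boxes are disjoint, it avoids the frontier of this set, hence is contained in it. Thus $V_n(\xi^j)$ avoids $\wt Z_n^+(\xi^i)$. As it is connected and contains $\wt x^j$, it lies in $U_n^+(\xi^i)$. The other inclusion is symmetric.
\end{proof}

\section{Contraction of the leaves: proof of Theorem~\ref{t.leaf}}

Corollary~\ref{c.block} holds in the universal cover, so we first show that typical leaves do not wind around $M$. This step is void if $M$ is simply connected. We then show that a leaf which is not contracted would accumulate on a second invariant measure, in a way that the corollary forbids.

Let $f_*$ be the endomorphism of the deck group $\Gamma$ defined by $\wt f\circ\gamma=f_*(\gamma)\circ\wt f$.

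\begin{lema}\label{l.kernel}
There is $k$ such that all the iterates of $f_*$ are injective on $H=f_*^k(\Gamma)$.
\end{lema}
\begin{proof}
By Lemma~\ref{l.cover}, the set $\bigcap f^n(M)$ has zero two-dimensional Hausdorff measure. So its topological dimension is at most one~\cite[Chapter VII]{HW}, and it has a cover by small open sets whose nerve is a finite graph. This cover contains some $f^n(M)$, and $f^n$ then factors through the graph up to homotopy.

Thus $f_*^n=\iota\circ\varrho$, where $\varrho$ takes values in a free group $F$ of finite rank. Let $\theta=\varrho\circ\iota$. The ranks of the free groups $\theta^j(F)$ are eventually constant. Free groups of finite rank are Hopfian, so the kernels of $\theta^j$ stabilize. Hence so do the kernels of $f_*^j$.
\end{proof}

The next lemma is a standard count in Bass--Serre theory; see~\cite{SW} for the background.

\begin{lema}\label{l.tree}
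Let a group $H$ with $g$ generators act on a simplicial tree $\cT$, with trivial edge stabilizers and $2m$ orbits of edges, where $m=3g+3$. Suppose that representatives $e_1^-,e_1^+,\dots,e_m^-,e_m^+$ lie in this order on a geodesic, and that $e_i^-,e_i^+$ share a vertex $o_i$. Let $\cT_i$ be the component containing $o_i$ after these two edges are removed. Then some $\cT_i$ is disjoint from all its images by $H\setminus\{1\}$.
\end{lema}
\begin{proof}
Let $\cT^*$ be a minimal invariant subtree. Each component of $\cT\setminus\cT^*$ is attached by a single edge, so it is disjoint from its translates. We may thus assume that $\cT^*$ meets every $\cT_i$. It then contains $e_i^\pm$ for $1<i<m$. If one of these $o_i$ has valence two in $\cT^*$, its stabilizer is trivial, and $\cT_i$ is its fiber under the retraction onto $\cT^*$. In this case we are done.

Otherwise, call a vertex of the finite graph $\cT^*/H$ special if its group is non-trivial or its valence is at least three. The special vertices have total valence at least $2(m-2)>6g$. Let $b$ be the first Betti number of this graph and $c$ its number of non-trivial vertex groups. Grushko's theorem gives $b+c\leq g$. By minimality the other vertices have valence two. So the total valence of the special vertices is at most
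$$3\sum(\mathrm{valence}-2)+4c=6b-6+4c\leq6g,$$
a contradiction.
\end{proof}

\begin{propo}\label{p.lift}
For $\mu$-almost every $x$, the restriction of $f^k$ to $K(x)$ has a continuous lift $F\colon K(x)\to\wt M$. It satisfies $F(K(x))\subset K(F(x))$.
\end{propo}
\begin{proof}
The inclusion holds for any continuous lift. Suppose that the set of $\xi$ for which there is none is not null. Choose the lifts $\wt x$ measurably and set $\wt y=\wt f^k(\wt x)$. After reducing this set, the points $\xi_k$ lie in one block, and the points $\wt y$ lie in one lift of its cylinder. By Fubini's theorem we can choose $m$ of them which satisfy Corollary~\ref{c.block}(c) for some $n$, with $m$ as in Lemma~\ref{l.tree}.

The $H$-translates of the $2m$ hypersurfaces $\wt Z_n^\pm$ are disjoint or equal, and form a locally finite family. Let $\cT$ be the dual tree. If $\gamma\in H$ preserves $\wt Z_n^\pm$, then $f_*^n(\gamma)$ preserves the lift $\wt\Delta_n^\pm$, so $\gamma=1$ by Lemma~\ref{l.kernel}. The edges are aligned by (c). The two edges associated with one point are adjacent, because $f^n$ maps the horizontal segment joining them into the box of that point.

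By Lemma~\ref{l.tree}, for one of our points the set $\Int V_n$ is disjoint from its $H$-translates. Then $V_{n+1}$ projects homeomorphically onto a closed set $V\subset\wt M/H$.

The map $\wt f^k$ induces $\psi\colon M\to\wt M/H$. Let $C\ni x$ be a contracted continuum. The component of $\psi(C)\cap V$ containing $\psi(x)$ lifts to a contracted continuum through $\wt y$. By Corollary~\ref{c.block}(b) it avoids the frontier of $V$, so it is the whole continuum $\psi(C)$. Therefore $\psi(K(x))\subset V$. This provides a lift, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.leaf}]
The contracted continua form a Borel subset of the hyperspace of $M$. Hence $\{x: K(x)\cap O\neq\emptyset\}$ is analytic for $O$ open, and $x\mapsto K(x)$ is $\mu$-measurable.

By Proposition~\ref{p.lift} and Corollary~\ref{c.block}(a), the points of $K(x)$ close to $x$ are mapped by $f^k$ into $W(\xi_k)$. So there is a measurable function $\rho>0$ such that
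$$K(x)\cap B(x,\rho(\xi))\subset W(\xi).$$
Fix a typical $\xi$. Suppose that each $z\in K(x)$ satisfies $d(f^n(z),f^n(x))<\rho(\xi_n)$ for some $n$. By compactness, $f^n(K(x))\subset W(\xi_n)$ for all large $n$, as required.

Assume then that some $z\in K(x)$ never satisfies this inequality. Let $\theta$ be a limit of the empirical measures of $(x,z)$ under $f\times f$. Its first marginal is $\mu$, and it is not carried by the diagonal. Let $E$ be one of a sequence of compact sets, of measure tending to $1$, on which $K$ is continuous. The orbit of $(x,z)$ visits the compact set $\{(y,w): y\in E,\ w\in K(y)\}$ with frequency $\mu(E)$. Therefore $w\in K(y)$ for $\theta$-almost every $(y,w)$.

Passing to an ergodic component, we may assume that almost every pair $(y,w)$ is recurrent and off the diagonal. The second marginal $\nu$ is then ergodic.

If $\nu$ is aperiodic, then $f^k(w)$ is the projection of a regular point for $\nu$. Let $F$ be the lift on $K(y)$ given by Proposition~\ref{p.lift}. We have $F(w)\in K(F(y))$, so Corollary~\ref{c.block}(a), applied to $\nu$, shows that $y$ and $w$ are asymptotic. This contradicts recurrence.

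If $\nu$ is periodic, a single point $q$ belongs to $K(y)$ for a set of $y$ of positive measure. Since $f^k(q)$ has countably many lifts, Proposition~\ref{p.lift} gives a non-null subset of a block whose leaves, based in one lift of the cylinder, have a common point. This contradicts Corollary~\ref{c.block}(b) and (c).
\end{proof}

\section{The one-dimensional model: proof of Theorem~\ref{t.reduction}}

As in~\cite{CP}, the idea is to collapse stable manifolds. We do this by means of functions built from the heights.

\paragraph{The space $X$ and the maps $\pi,h$.} Let $\mathcal A$ be the set of continuous functions $u\colon M\to\RR$ such that:
\begin{enumerate}
\item[(i)] $u$ is constant on every contracted continuum;
\item[(ii)] for a dense set of values $c$, all the components of $u^{-1}(c)$ are contracted.
\end{enumerate}
Choose a dense sequence $(u_i)$ in $\mathcal A$. Let $\pi\colon M\to X$ be the quotient whose fibers are the components of the fibers of $(u_i)\colon M\to\RR^{\mathbb N}$. This is the monotone-light factorization, and $X$ is a locally connected metric continuum. If $u\in\mathcal A$ then $u\circ f\in\mathcal A$, so $f$ induces a continuous map $h$.

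For $c$ as in (ii), the compact set $\pi(u^{-1}(c))$ is totally disconnected. Indeed, the preimage of a continuum in it is connected, hence contracted, hence contained in a fiber. Each point of $X$ has small neighborhoods which are components of sets $\{c_i<u_i<c_i',\ i\leq l\}$, with $c_i,c_i'$ as in (ii). Their frontiers lie in finite unions of zero-dimensional compact sets. Thus $\dim X\leq1$.

Let $G\subset X$ be a finite graph. Every map $G\to\RR/\ZZ$ extends to $X$ by~\cite[Chapter VI]{HW}. Since the fibers of $\pi$ are connected, a map $X\to\RR/\ZZ$ lifts to $\RR$ as soon as its composition with $\pi$ does. Hence $b_1(G)\leq b_1(M)$. A connected graph with maximal $b_1$ contains every circle of $X$, since otherwise one could add a cycle to it. So $X$ is a local dendrite.

\paragraph{Typical fibers.} Let $\mu$ be aperiodic and $\xi$ typical. By Theorem~\ref{t.leaf}, there are $n$ and a block containing $\xi_n$ such that
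$$f^n(K(x))\subset W(\xi_n)\cap\Int Q.$$
On $f^{-n}(Q)$ put $\bar v=v\circ f^n-v(f^n(x))$. The component of $\{\bar v=0\}$ through $x$ is contracted, so it equals $K(x)$. In particular it avoids $f^{-n}(\partial Q)$. For small $\eps>0$, so does the component of $\{|\bar v|\leq\eps\}$ through $x$.

Let $O$ be the component of $\{|\bar v|<\eps\}$ through $x$. It is open, and $|\bar v|=\eps$ on its frontier. The function $u$ equal to $\eps-|\bar v|$ on $O$ and to $0$ elsewhere is continuous.

Almost every level set of $v$ is one of the stable graphs, so $u$ satisfies (ii). If $u$ were not constant on a contracted continuum $C$, then $f^n(C)$ would meet a set of graphs of positive measure, against~\eqref{e.null}. Thus $u\in\mathcal A$. As $K(x)$ is contracted and is a component of $\{u=\eps\}$, it is the fiber of $\pi(x)$.

The set $O$ is a union of fibers, and $\bar v$ is constant on each of them. On a short horizontal segment $\gamma$ through $x$, the function $\bar v$ changes sign and vanishes only at $x$. So an arc in $\pi(\gamma)$ joining the images of the ends of $\gamma$ contains $\pi(x)$ in its interior.

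\paragraph{Measures.} The measure $\pi_*\mu$ is non-atomic by~\eqref{e.null}. An invariant measure projecting to it is carried by the leaves of $\mu$-generic points, so it equals $\mu$.

Finally $\diam f^n(K(x))\to0$ in measure. Hence, for almost every backward orbit $(x_{-n})$, the nested sets $f^n(K(x_{-n}))$ shrink to $x_0$. The backward orbit is therefore determined by its projection, which gives the isomorphism of natural extensions. \qed

\section{Approximation by periodic orbits: proof of Theorem~\ref{t.closing}}

The theorem will follow from a one-dimensional statement. It is related to Blokh's theorem on recurrent points of arc type in dendrites~\cite{B}, and to the structure of graph maps without periodic points~\cite{MS}.

\begin{propo}\label{p.1D}
Let $h$ be a continuous map of a local dendrite $X$. Let $\nu_1,\dots,\nu_l$ be distinct aperiodic measures, for which almost every point is interior to an arc. If none of them is a limit of periodic measures, then they are irrational rotations, and $X$ contains $l$ disjoint circles.
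\end{propo}

If all arcs of positive measure grow under iteration, they cover each other and produce periodic orbits. If they do not, the absence of periodic points forces the return maps to be translations.

\subsection{Preliminaries}

We use the basic properties of local dendrites~\cite[\S51]{Ku}. Give $X$ a geodesic metric~\cite{Bi} of diameter at most one. Its universal cover $\wt X$ is a locally compact real tree; let $\wt h$ be a lift of $h$. The branch points of $X$ are countable. The points interior to arcs are covered by an increasing sequence of connected finite graphs $G_j$, each containing all the circles.

Let $\nu$ be one of the measures. The \emph{mass} of a subset of $\wt X$ is the measure of its projection. The mass of an arc $[a,b]$ is continuous in $(a,b)$.

\begin{lema}\label{l.mass}
\emph{(a)} For $\eta>0$ there is a finite family of arcs of $X$ of positive measure, such that every arc of $\wt X$ of mass larger than $\eta$ contains a lift of one of them.

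\emph{(b)} Let $B(\delta,\eta)$ be the set of $x\in X$ such that every arc of length $\delta$ starting at a lift of $x$ has mass larger than $\eta$. This set is open, and its measure tends to $1$ as $\eta\to0$.
\end{lema}
\begin{proof}
(a) Take $j$ with $\nu(X\setminus G_j)<\eta/2$, and subdivide the edges of $G_j$ into arcs of measure less than $\eta/4$. An arc of $\wt X$ meets the preimage of $G_j$ in a subarc, which is a union of lifted pieces and of at most two partial ones.

(b) Almost every $x$ has exactly two germs of arcs, and both are charged by $\nu$. The conclusion follows from the continuity of the mass and the compactness of spheres.
\end{proof}

\begin{lema}\label{l.covering}
Let $A_0,\dots,A_p=A_0$ be arcs of a real tree, and $g_i$ continuous maps of the tree with $g_i(A_{i-1})\supset A_i$. Then some point of $A_0$ follows this cycle twice and returns to itself.
\end{lema}
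\begin{proof}
Choose $a,b\in A_{i-1}$ mapped to the ends of $A_i$. Send each $y\in A_i$ to its first preimage in $[a,b]$. This right inverse of $g_i$ is monotone. Composing twice around the cycle gives an increasing map of $A_0$, which has a fixed point.
\end{proof}

\begin{lema}\label{l.signs}
Let $A_1,\dots,A_p\subset X$ have positive measure, and let $s_i\colon A_i\to\RR$ be measurable injections. There is $\sigma\in\{+,-\}^p$ such that each of $\sigma$ and $-\sigma$ is the sign vector of $\big(s_i(h^j(a_i))-s_i(a_i)\big)_i$, for some arbitrarily large $j$ and some $a_i\in A_i\cap h^{-j}(A_i)$.
\end{lema}
\begin{proof}
Take an ergodic component of $\nu^p$ which charges $\prod A_i$. Its marginals are $\nu$. Restrict it to $\prod A_i$ and push it to $\RR^p$. The result has non-atomic marginals, so its support contains two points differing in every coordinate. By ergodicity, orbits travel from any neighborhood of either point to any neighborhood of the other.
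\end{proof}

\subsection{Proof of Proposition~\ref{p.1D}}

We use the Kantorovich distance between measures. In this section $\delta>0$ is chosen so that $\nu$ is at distance more than $6\delta$ from the periodic measures and from the other $\nu_i$. We also require that closed balls of radius $3\delta$ in $\wt X$ project injectively. Choose $\eta>0$ such that $B=B(\delta,2\eta)$ has measure larger than $1-\delta$.

\paragraph{Thin arcs.} A continuum $C\subset\wt X$ is \emph{$\eta'$-thin} if every arc in every $\wt h^n(C)$, $n\geq0$, has mass at most $\eta'$. We use the same word for its projection. If an iterate of a $2\eta$-thin continuum meets the preimage of $B$, it lies within $\delta$ of any point of the intersection.

Let $a$ be $\nu$-generic. It visits $B$ with lower frequency larger than $1-\delta$. So there is $n(a)$ with the following property:
\begin{itemize}
\item[$(*)$] if $n\geq n(a)$, and $C$ contains a lift of $a$ and is $2\eta$-thin at the times $0,\dots,n-1$, then the $n$-th empirical measure of every point of $C$ is within $3\delta$ of $\nu$.
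\end{itemize}

We claim that, for each $\eta'\in(0,\eta]$, there is an $\eta'$-thin arc of positive measure. Suppose not, and consider the family given by Lemma~\ref{l.mass}(a) for $\eta'$. In each member choose a very short subarc of positive measure around a generic point $a$. This subarc first fails to be $\eta'$-thin at a time $n\geq n(a)$, and at that time it covers a member of the family. These coverings contain a cycle. Lemma~\ref{l.covering} and $(*)$ then give a periodic measure within $3\delta$ of $\nu$. This contradiction proves the claim.

The iterates of such an arc cover almost all of $X$, and a continuum of $\wt X$ meets any arc in a connected set. Hence every arc of positive measure contains an $\eta'$-thin subarc of positive measure.

Fix an $\eta$-thin arc $I\subset B$ with $\ell=\nu(I)>0$, and let $Y=\bigcup_{n\geq0}h^n(I)$. By $(*)$, the set $Y$ contains no periodic point, and the sets $Y$ associated with different $\nu_i$ are disjoint.

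Let $N$ be the closed ball of radius $3\delta$ around a point of $I$; it is a tree. If $h^n(I)$ meets $I$, then $C=I\cup h^n(I)$ is $2\eta$-thin. Using Lemma~\ref{l.covering}, we get:
\begin{itemize}
\item[$(**)$] if $h^j(C)$ meets $I$, it is contained in $N$; if moreover $j\geq1$, no arc $A\subset C$ satisfies $h^j(A)\supset A$.
\end{itemize}
Order $I$, and let $t\colon I\to[0,\ell]$ be the distribution function of $\nu|_I$. Extend $t$ to $N$ by the nearest-point retraction onto $I$.

\paragraph{Returns avoid the side branches.} \emph{Suppose that $h^n(I)$ meets $I$. For almost every $c\in I$, if $0<t(h^n(c))<\ell$, then $h^n(c)\in I$.}

Otherwise $C\setminus I$ contains an arc $A_3$ of positive measure which retracts to a point $o\in I$ with $0<t(o)<\ell$. We may take $A_3$ on a geodesic issued from $o$. Let $A_1,A_2$ be the components of $I\setminus\{o\}$. Apply Lemma~\ref{l.signs}, with $s_i$ the distance to $o$ in $N$. One of $\pm\sigma$ has two signs $+$. So $h^j$ moves two points away from $o$, along two different branches. The arc between these points covers itself, against $(**)$.

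\paragraph{Returns are monotone.} \emph{For almost every triple $a<c<b$ in $I$, if $h^n(a),h^n(b)\in I$, then $h^n(c)\in[h^n(a),h^n(b)]$.}

Suppose not. By the previous step, and up to exchanging the roles of $a$ and $b$, there are sets $A_1<A_2<A_3$ of positive measure in $I$ such that $h^n(b)\in[h^n(a),h^n(c)]$ for all $(a,c,b)\in A_1\times A_2\times A_3$. Lemma~\ref{l.signs} gives such a triple and $j>n$ with $h^j(a)\in A_1$, $h^j(a)<a$ and $h^j(b)\in A_3$. Then $h^j([a,c])$ contains $h^j(a)$ and $h^j(b)$. It therefore contains $[a,c]$, against $(**)$.

\paragraph{Returns are translations.} Let $E_n=I\cap h^{-n}(I)$. By the previous step and the invariance of $\nu$,
$$\nu([h^n(a),h^n(b)])\geq\nu([a,b])\quad\text{for almost every }(a,b)\in E_n^2.$$
Poincar\'e recurrence in $I\times I$ forces equality. Hence $t\circ h^n=\pm t+\theta_n$ almost everywhere on $E_n$.

Choose an $\eta'$-thin arc $I'$ of positive measure in $\{\ell/3\leq t\leq2\ell/3\}\cap I$, with $\eta'<\ell/3$. If $h^n(I')$ meets $I'$, then $0<t<\ell$ on $h^n(I')$. By the first step, almost every point of $I'$ then belongs to $E_n$.

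Suppose that $\nu(I'\cap h^{-n}(I'))>0$. If the sign were $-$, or if $\theta_n$ vanished, a set of positive measure would be periodic. So $h^n$ acts on $I'$, in the coordinate $t$, as a translation by $\theta_n\neq0$.

\paragraph{The rotation.} Use $t$ to identify $I'$ with an interval $[0,\ell')$ with Lebesgue measure. By ergodicity there are return times $n_\pm$ whose translations satisfy $\theta_\pm\in\pm(0,\ell'/2)$. Apply $h^{n_+}$ on $[0,-\theta_-)$, and $h^{n_-}$ on $[-\theta_-,\theta_+-\theta_-)$. This defines a rotation of $[0,\theta_+-\theta_-)$, which is irrational since $\nu$ is aperiodic.

The tower over this rotation with heights $n_\pm$ is the usual L-shaped fundamental domain of the compact group
$$(\RR\times\ZZ)\big/\big\langle(\theta_+,-n_+),(\theta_-,-n_-)\big\rangle\ \simeq\ \RR/\ZZ\times\ZZ/q\ZZ.$$
The tower map is the translation by $(0,1)$. The natural map from the tower to $X$ sends Haar measure to an invariant probability which is absolutely continuous with respect to $\nu$, hence to $\nu$. A factor of an ergodic translation is its quotient by a closed subgroup. As $\nu$ is non-atomic, it is an irrational rotation.

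\paragraph{The circle.} We adapt the first-return argument of~\cite[Section 6]{CP}. Let $g=h^{n_+}$. Choose $y$ and a typical $x$ with $x<y<g(x)$ in $I'$. By recurrence there is $p\geq2$ with $g^p(x)\in I'$ and $g^p(x)<y$. Suppose that the continuum
$$T=I\cup\bigcup_{0\leq j<p}g^j([x,g(x)])\subset Y$$
contains no circle, so that it is a tree. Let $T^-$ be the component of $T\setminus\{y\}$ containing $x$, and let $j\geq1$ be the first index with $g^{j+1}(x)\in T^-$.

Then $y\in g^j([x,g(x)])$, so $g^j(I')$ meets $I'$. It follows that $g^j(x)$ and $g^{j+1}(x)$ belong to $I$, and that $t(g^{j+1}(x))=t(g^j(x))+\theta_+$. Thus $g^j(x)\in T^-$, a contradiction. Each of the disjoint sets $Y$ therefore contains a circle. \qed

\subsection{Proof of Theorem~\ref{t.closing}}

Let $\mu$ be aperiodic, and suppose that $\pi_*\mu$ is a limit of periodic measures of $h$. The preimage of each of these periodic orbits is compact and forward invariant, so it carries an ergodic measure $\mu_j$. The projection of $\mu_j$ is atomic, so $\mu_j$ is periodic by Theorem~\ref{t.reduction}. Every limit of the $\mu_j$ projects to $\pi_*\mu$, hence equals $\mu$.

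Consequently, distinct exceptional measures project to distinct measures satisfying the hypotheses of Proposition~\ref{p.1D}. Since $l$ disjoint circles form a graph with $b_1=l$, there are at most $b_1(M)$ of them. Each is a non-atomic factor of its natural extension, which is an irrational rotation by Theorem~\ref{t.reduction}. So each is itself an irrational rotation. \qed

\section{A $C^1$ counterexample: proof of Theorem~\ref{t.C1}}\label{s.C1}

We first build a Lipschitz map $F$. It flattens the plane towards a line containing the odometer, and from time to time it pushes nearby points away along a binary tree. These pushes become rare at small scales, but they remain much more frequent than the returns of the odometer. A change of coordinates then makes the map $C^1$.

\paragraph{The Cantor set.} We work in $\CC$. The letter $C$ denotes constants independent of all the parameters. Fix a small $b>0$ and set
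$$T_j=2^{\lceil j/3\rceil},\qquad \tau_j=T_j\big(2+T_j\log_2(1/b)\big).$$
Choose $j_0\geq2$ such that $2\tau_j<2^{j-1}$ for $j\geq j_0$. Then choose radii $1=\rho_0>\rho_1>\cdots$, with $\rho_{j+1}/\rho_j$ much smaller than $b^{T_j}$ and than $e^{-100j}$.

A word $v\in\{0,1\}^j$ is read as an element of $\{0,\dots,2^j-1\}$, with the least significant digit first. We write $v^+=v+1 \bmod 2^j$. The \emph{children} of $v$ are $v0$ and $v1$. Put
$$x_\emptyset=0,\quad x_{v0}=x_v-2\rho_{j+1},\quad x_{v1}=x_v+2\rho_{j+1},\quad p_v=x_v+10\rho_{j+1},\quad D_v=\overline B(x_v,\rho_j).$$
These discs define a Cantor set $\cC\subset\RR$. Let $c$ be its point with address $111\cdots$.

Let $i(v)$ be the number of initial $1$'s of $v$. We call $v$ \emph{internal} if $|v|<3i(v)+j_0$, and \emph{terminal} if equality holds. A non-empty word is internal or terminal exactly when its parent is internal. Under $w\mapsto w^+$, a word of length $j-1$ is internal at least once in every $T_j$ steps.

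\paragraph{The map $F$.} Let $v$ have length $j$ and parent $w$. Choose a smooth path $e_v\colon[0,\rho_j]\to\overline B(x_w,10\rho_j)$, of speed at most $C$, with the following properties.
\begin{itemize}
\item[--] It equals $p_v$ on $[0,4\rho_{j+1}]$ and $p_w$ near $\rho_j$.
\item[--] It first follows the real axis, with $e_v(s)\geq\max(p_v,x_v+2s)$, until it leaves the vertical strip over $D_v$. It never returns to this strip.
\item[--] If $v=w1$, it continues along the real axis. If $v=w0$, it crosses the strip over $D_{w1}$ at height $2\rho_j$.
\end{itemize}
For the empty word we take a real path of the same kind, ending at $8$.

Set $R=8$ outside $D_\emptyset$. For $v$ internal, set
$$R(z)=e_{v^+}(|z-x_v|)\quad\text{on }D_v\setminus(D_{v0}\cup D_{v1}).$$
For $v$ terminal, use the same formula on the part $|z-x_v|\geq40\rho_{j+1}$ of $D_v$, and the translation $z-x_v+x_{v^+}$ on the part $|z-x_v|\leq20\rho_{j+1}$. In between, take a convex combination given by a radial cutoff.

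The map $R$ extends continuously at $c$, and induces the odometer on $\cC$. It is smooth outside $c$, with $\|DR\|\leq C$. For a child $u$ of a word $v$ of length $j$,
\begin{equation}\label{e.child}
R(D_u)\subset\overline B(x_{v^+},10\rho_{j+1}).
\end{equation}
Let $A(x+iy)=x+iby$ and $F=A\circ R$.

\begin{lema}
No periodic orbit of $F$ meets $\Omega=\bigcup_{|v|=j_0-1}\overline B(x_v,10\rho_{j_0})$.
\end{lema}
\begin{proof}
Say that a periodic orbit $(z_n)$ has \emph{depth $j$} if there are words $v_n$ of length $j$, with $v_{n+1}=v_n^+$, such that $|z_n-x_{v_n}|\leq40\rho_{j+1}$ whenever $v_n$ is internal or terminal.

In this case $z_n$ lies in the disc of a child of $v_n$ whenever $v_n$ is internal. Indeed, otherwise $z_{n+1}-x_{v_{n+1}}$ is real and at least $10\rho_{j+1}$. From then on this difference stays real, never decreases, and at least doubles at each internal time, which is absurd. By~\eqref{e.child} it follows that $|z_n-x_{v_n}|\leq10\rho_{j+1}$ for all $n$.

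All the words of length less than $j_0$ are internal. The properties of the paths thus give $F^{-1}(\Omega)\subset\Omega$. So a periodic orbit meeting $\Omega$ stays in $\Omega$, and has depth $j_0-1$. We show that depth $j-1$ implies depth $j$, for $j\geq j_0$. This proves the lemma, since an orbit of depth $j$ has at least $2^j$ points.

Let $(w_n)$ be the words of length $j-1$, and call $n$ \emph{active} if $w_n$ is internal. At the other times, $R$ is a translation on $\overline B(x_{w_n},10\rho_j)$. At an active time, $z_n\in D_{v_n}$ for a child $v_n$ of $w_n$; put $s_n=|z_n-x_{v_n}|$. Let $n'\leq n+T_j$ be the next active time. We say that there is a \emph{jump} at $n$ if $v_{n'}\neq v_n+n'-n$.

If $s_n<40\rho_{j+1}$, there is no jump. If $s_n\geq40\rho_{j+1}$, then $R(z_n)=e_{v_n^+}(s_n)$, and there are two possibilities:
\begin{itemize}
\item[--] there is no jump, and $s_{n'}\geq2s_n$;
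\item[--] there is a jump, it changes the last digit from $0$ to $1$, and $s_{n'}\geq b^{T_j}\rho_j\geq40\rho_{j+1}$.
\end{itemize}
Since $s_n\leq\rho_j$, each jump is followed by another within $\tau_j$ steps. Between the two, the odometer must change the last digit back to $0$. This requires $w_n=1\cdots1$, which occurs once in every $2^{j-1}>2\tau_j$ steps. Hence there are no jumps. By periodicity $s_n<40\rho_{j+1}$ at all active times, and the orbit has depth $j$.
\end{proof}

\paragraph{The change of coordinates.} For $|v|=j\geq1$, put $a_v=2^{-2+v/2^j}\in[\frac14,\frac12]$. Then
\begin{equation}\label{e.ratio}
\log_2(a_{v^+}/a_v)=2^{-j}-1\ \text{ if }v=1\cdots1,\qquad \log_2(a_{v^+}/a_v)=2^{-j}\ \text{ otherwise}.
\end{equation}
Let $\chi_j$ be a smooth decreasing function, equal to $1$ on $[0,10\rho_{j+1}]$ and to $0$ on $[\rho_j/2,\infty)$, with $|s\chi_j'(s)|\leq1/(10j)$. Define
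$$\Phi_j(z)=x_v+a_v^{\chi_j(|z-x_v|)}(z-x_v)\quad\text{on each }D_v,\ |v|=j,$$
and $\Phi_j(z)=z$ elsewhere. The maps $\Phi_1\circ\cdots\circ\Phi_j$ converge to a homeomorphism $\Phi$, which is a diffeomorphism outside $\cC$. On $D_v\setminus(D_{v0}\cup D_{v1})$,
$$\|\omega(z)^{-1}D\Phi(z)-\mathrm{Id}\|\leq\frac1{2|v|},\qquad\text{where }\ \omega(z)=\prod_{u\neq\emptyset}a_u^{\chi_{|u|}(|z-x_u|)}.$$

A continuous map which is $C^1$ outside a closed subset of a line, and whose derivative extends continuously, is $C^1$. Since $\omega$ tends to $0$ at $\cC$, the map $\Phi$ is $C^1$. So $f=\Phi\circ F\circ\Phi^{-1}$ is $C^1$ outside $\Phi(\cC)\subset\RR$, with
$$Df(\Phi(z))=D\Phi(F(z))\,A\,DR(z)\,D\Phi(z)^{-1}.$$

Let $z\in D_v\setminus(D_{v0}\cup D_{v1})$, and let $w$ be the parent of $v$. By~\eqref{e.child} and~\eqref{e.ratio},
$$\omega(F(z))/\omega(z)\leq8\cdot2^{-i(w)}.$$
Outside $D_0\cup D_1$ this ratio is at most $1$. Hence $|\det Df|\leq Cb$, and $Df$ tends to $0$ at $\Phi(c)$.

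Now let $x\in\cC\setminus\{c\}$, with an address beginning with exactly $i$ digits $1$. Near $x$ we have $F(z)=F(x)+A(z-x)$. Write $\log_2(\omega(F(z))/\omega(z))$ as
$$\sum_v\chi_{|v|}(|z-x_v|)\log_2\frac{a_{v^+}}{a_v}+\sum_v\Big[\chi_{|v|}(|F(z)-x_{v^+}|)-\chi_{|v|}(|z-x_v|)\Big]\log_2a_{v^+}.$$
As $z\to x$, the first sum tends to $1-i$ by~\eqref{e.ratio}. In the second sum, only the two longest words with $F(z)\in D_{v^+}$ can contribute. Their lengths tend to infinity, and each term is $O(\log(1/b)/|v|)$. Therefore $Df$ tends to $2^{1-i}A$ at $\Phi(x)$.

Thus $f$ is $C^1$, and it is area-contracting if $b$ was chosen with $Cb<1$. It sends the disc of radius $20$ into its interior. The set $\Phi(\Omega)$ is a neighborhood of the odometer $\Phi(\cC)$ and contains no periodic point. \qed

\end{document}
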